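\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{ntt}[thm]{}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\zl}{\mathbb{Z}_{(2)}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Splitting degrees of quadratic forms]{Splitting degrees of quadratic forms in the powers of the fundamental ideal.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k$ we find the best possible bound for the greatest common divisor of the degrees of
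the splitting fields of a quadratic form of given dimension in $I^k$, in characteristic not $2$.
For $k=3$ this is the torsion index of the spin group, computed by Totaro.
We obtain the bound by determining the cycles on the maximal orthogonal Grassmannian
which are rational for all forms in $I^k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a non-degenerate quadratic form of dimension $2n+2$ and trivial discriminant over a field $F$
of characteristic not $2$. The degrees of the finite extensions of $F$ over which $q$ becomes hyperbolic have greatest common divisor
$2^{\tau(q)}$ for some $\tau(q)\le n$. Let $I^kF$ be the $k$-th power of the fundamental ideal of the Witt ring, and put
$$
\tau_k(n)=\max\{\tau(q)\mid q\in I^kF,\ \dim q=2n+2\},\qquad k\ge 2,
$$
where $F$ varies as well. This number measures how much easier it is to split a form once its first cohomological invariants vanish.

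It is classical that $\tau_2(n)=n$. The integer $2^{\tau_3(n)}$ is Grothendieck's torsion index of $Spin_{2n+2}$.
Totaro \cite{To} determined it for all $n$; in particular,
$$
\tau_3(n)=n-2\log_2n+O(1).
$$
Partial splitting of forms in $I^3$ was studied afterwards in \cite{DKM} and \cite{KM}.
These works rest on the generic torsor under the spin group, and no algebraic group is known to play this role for $k\ge 4$.
In that range Vishik's theorems \cite{Vi05,Vi07} produce rational cycles modulo $2$, and hence upper bounds for $\tau_k(n)$
(for the $J$-invariant of forms in $I^k$ see also \cite{JI}).
The obvious test forms, orthogonal sums of Pfister forms, satisfy $\tau(q)\le (n+1)/2^{k-1}$.
To our knowledge, even the leading term of $\tau_4(n)$ was unknown.

In this paper we determine $\tau_k(n)$ for all $k$ and $n$.
We do so by means of an explicit subring $R_k$ of a polynomial ring (see Definition~\ref{defR}).
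Theorem~\ref{main} says that, $2$-locally, $R_k$ gives rational cycles on the maximal orthogonal Grassmannian of every form in $I^k$,
and that for a suitable form there are no other rational cycles. Such a form replaces the generic torsor.

Let $\alpha(i)$ be the number of ones in the binary expansion of $i$, and let $v$ be the $2$-adic valuation.
The consequences for $\tau_k(n)$ are as follows.
\begin{itemize}
\item[(i)] There is an exact formula (Theorem~\ref{exact}):
$$
\tau_k(n)=n+\min_m\Big(v(\chi(m))-\sum_j m_j+\sum_{\alpha(j)\ge k-1}\alpha(m_j)\Big).
$$
Here $m=(1^{m_1}3^{m_3}\ldots)$ runs over the partitions of $n(n+1)/2$ into odd parts, and $\chi$ is the irreducible character of the symmetric group
attached to $(n,n-1,\ldots,1)$.
\item[(ii)] If $s$ is the number of positive integers $i\le n$ with $\alpha(i)\ge k-1$, then $s/2\le\tau_k(n)\le s$ (Proposition~\ref{bounds}).
\item[(iii)] For fixed $k\ge 3$ and $\lambda=\log_2 n\to\infty$ we have (Theorem~\ref{asym})
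$$
\tau_k(n)=n-\frac{k-1}{(k-2)!}\,\lambda^{k-2}+\frac{k-3}{(k-3)!}\,\lambda^{k-3}\log_2\lambda+O(\lambda^{k-3}).
$$
\end{itemize}
So for each fixed $k$, membership in $I^k$ improves the trivial exponent $n$ only by a power of $\log n$.

We end with forms of dimension less than $2^{k+1}$. The theorems of Pfister \cite{Pf} and Rost \cite{Ro} on forms
of dimension $12$ and $14$ in $I^3$ turn out not to extend to dimensions $28$ and $30$ in $I^4$
(see \ref{small} and \ref{I4}).

\section{Preliminaries.}

Here we fix the notation and collect what we need about maximal orthogonal Grassmannians
(see \cite[\S\S85--89]{EKM} and \cite{Vi05}).
Fields have characteristic not $2$, and $n\ge 1$. Chow groups have coefficients in $\zl$ unless we say otherwise.

\begin{ntt}\label{grass}
Let $q$ be a form of dimension $2n+2$ and trivial discriminant. The variety of its totally isotropic subspaces of dimension $n+1$
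has two isomorphic components of dimension $N=n(n+1)/2$. We denote either of them by $X(q)$. It has a point over an extension $K$ if and only if $q_K$ is hyperbolic.
Let $\EE$ be the dual of the tautological bundle, and let $c_i=c_i(\EE)$.

Let $A_n$ be the Chow ring of $X(q)$ for $q$ hyperbolic. It contains the special Schubert classes $e_1,\ldots,e_n$; we put $e_i=0$ for $i>n$.
By \cite[\S86]{EKM} the products $e_I=\prod_{i\in I}e_i$, $I\subset[1,n]$, form a basis of $A_n$, the product $e_1\cdots e_n$ is the class of a point, and $c_i=2e_i$ for $i\ge1$.
The Chern polynomial $c(z)=\sum c_iz^i$ satisfies $c(z)c(-z)=1$, that is,
\begin{equation}\label{rel}
c_i^2=2(c_{i-1}c_{i+1}-c_{i-2}c_{i+2}+\ldots\pm c_{2i}).
\end{equation}
Hence $e_i^2\equiv e_{2i}\bmod 2A_n$. The ring $A_n\otimes\qq$ is generated by the $c_i$. This identifies the rings $A_n$ for different fields and components
with each other, and with the singular cohomology of the corresponding complex variety.
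\end{ntt}

\begin{ntt}\label{rational}
For arbitrary $q$ let $R(q)\subset A_n$ be the image of $\CH(X(q))$ under extension of scalars to an algebraic closure. Its elements are called rational.
The subring $R(q)$ contains the $c_i$, and its component of degree $N$ is generated by $2^{\tau(q)}e_1\cdots e_n$.

Let $\HH$ be the hyperbolic plane. Adding a fixed maximal isotropic subspace of $r\HH$ embeds $X(q)$ into $X(q\perp r\HH)$. The pull-back $A_{n+r}\to A_n$ sends $c_i$ to $c_i$, and it maps $R(q\perp r\HH)$ into $R(q)$.
\end{ntt}

\begin{lem}\label{reduce}
Let $\varphi$ be a form of dimension $2(n+r)+2$ and trivial discriminant. Let $K$ be the function field of the variety $Y$ of its totally isotropic subspaces of dimension $r$, and write
$\varphi_K\simeq q\perp r\HH$. Then $R(q)$ is the image of $R(\varphi)$ in $A_n$.
\end{lem}

\begin{proof}
Let $Z\subset Y\times X(\varphi)$ be the variety of pairs $U\subset W$. It is a Grassmann bundle over $X(\varphi)$.
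So $\CH(Z)$ is generated as a $\CH(X(\varphi))$-algebra by the Chern classes of the tautological bundle of $Y$.
The generic fibre of $Z\to Y$ is $X(q)$. The restriction $\CH(Z)\to\CH(X(q))$ is surjective and kills these Chern classes.
\end{proof}

\begin{lem}\label{special}
Let $\varphi$ be a non-degenerate form of even dimension and trivial discriminant over a ring of Laurent polynomials over $F$, with field of fractions $K$.
If $\psi$ is the fibre of $\varphi$ at an $F$-point, then $R(\varphi_K)\subset R(\psi)$.
\end{lem}

\begin{proof}
A cycle on $X(\varphi_K)$ extends to the smooth projective family $X(\varphi)$. The element of $A_n$ that it defines on a geometric fibre
is determined by its intersection numbers with the monomials in the $c_i$. These numbers do not depend on the fibre.
\end{proof}

\begin{ntt}\label{vishik}
We use two results of Vishik. Call an element of $A_n/2$ rational if it lies in the image of $R(q)$.
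\begin{itemize}
\item[(a)] Let $Q$ be a smooth projective quadric with $\dim Q>2i$. An element of $A_n/2$ of degree $i$ that is rational over $F(Q)$ is rational over $F$.
\item[(b)] The Steenrod operations satisfy $S^r(e_i)=\binom{i}{r}e_{i+r}$ in $A_n/2$, and they preserve rationality.
\end{itemize}
Part (a) is proved in \cite{Vi07} in characteristic $0$, for any smooth quasi-projective variety. In characteristic not $2$ it is proved in \cite{Ka13} and \cite{Fi} up to classes of
integral cycles of exponent $2$, and $A_n$ has no torsion. For (b) see \cite[\S4]{Vi05} or \cite[\S89]{EKM}.
\end{ntt}

\section{The ring $R_k$.}

We now define the ring which will describe the rational cycles. Fix $k\ge2$ and put
$$
J=\{i\ge1\mid \alpha(i)\le k-2\},\qquad S=\{i\ge1\mid\alpha(i)\ge k-1\}.
$$
Note that $i$ and $2i$ always lie in the same one of these sets. From now on the letter $j$ denotes an odd positive integer.

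\begin{dfn}\label{defR}
Let $A=\zl[p_1,p_3,p_5,\ldots]$ be a polynomial ring, with $p_j$ of degree $j$. Put
$$
y_i=2p_j^{2^a}\quad\text{for }i=2^aj,\qquad y_I=\prod_{i\in I}y_i\quad\text{for a finite set }I.
$$
Let $C\subset A$ be the $\zl$-subalgebra generated by all the $y_i$, and let
$$
R_k=C[\,p_j\mid j\in J\,]\subset A.
$$
\end{dfn}

Write $p^m=\prod_jp_j^{m_j}$. As $y_i^2=2y_{2i}$, the $y_I$ form a basis of $C$. They are the elements $2^{\sum_j\alpha(m_j)}p^m$.
Therefore $R_k$ has the basis
\begin{equation}\label{basis}
2^{w(m)}p^m,\qquad w(m)=\sum_{j\in S}\alpha(m_j).
\end{equation}

\begin{lem}\label{map}
Let $N_i(\EE)$ be the sum of the $i$-th powers of the Chern roots of $\EE$. The rule $p_j\mapsto\frac12N_j(\EE)$ defines a surjective homomorphism $A\to A_n$, which is bijective in degrees $\le n$.
It sends $y_i/2$ to an element congruent to $e_i$ modulo $2A_n$, and it kills $p_j$ for $j>2n$.
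\end{lem}

\begin{proof}
All the $c_i$, $i\geq 1$, are divisible by $2$, so Newton's identities give $N_i(\EE)\equiv\pm ic_i\bmod 4A_n$. Thus the image of $p_j$ lies in $A_n$ and is congruent to $e_j$.
Repeated squaring gives the assertion on $y_i/2$, and surjectivity follows by Nakayama's lemma.
In a degree $d\le n$ both rings have the same rank, since $d$ has as many partitions into odd parts as into distinct parts. Finally,
$$
\sum_{i\ge1}(-1)^{i-1}N_i(\EE)z^i=zc'(z)/c(z)=zc'(z)c(-z)
$$
is a polynomial of degree at most $2n$.
\end{proof}

We use the same symbols for elements of $A$ and for their images in $A_n$. The homomorphisms $A\to A_n$ commute with the maps $A_{n+r}\to A_n$.
Let $C_n$ and $R_{k,n}$ be the images of $C$ and $R_k$ in $A_n$. Put $\Lambda_n=C_n/2C_n$, and let $\mm\subset\Lambda_n$ be the ideal of elements of positive degree.

\begin{lem}\label{chern}
\begin{itemize}
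\item[(a)] The algebra $C_n$ is generated by $c_1,\ldots,c_n$. Its component of degree $N$ is generated by $2^ne_1\cdots e_n$.
\item[(b)] $\Lambda_n$ is the exterior algebra over $\ff_2$ on $y_1,\ldots,y_n$.
\item[(c)] For $\sigma>n$ we have in $\Lambda_n$
$$
y_\sigma\equiv\sum_{a<a'\le n,\ a+a'=\sigma}y_ay_{a'}\mod\mm^3.
$$
\end{itemize}
\end{lem}

\begin{proof}
We have $c(z)=\prod_j\exp(2p_jz^j/j)$. Since $v(u!)=u-\alpha(u)$, the element $(2p_j/j)^u/u!$ is a unit multiple of $2^{\alpha(u)}p_j^u$. Hence $c_i\in C_n$, and
\begin{equation}\label{cy}
c_i\equiv\sum y_I\mod 2C_n,
\end{equation}
where $I$ runs over the sets of positive integers with sum $i$. The right-hand side is $y_i$ plus products of elements of lower degree. So the $c_i$ generate $C_n$.

Apply \eqref{rel} to a monomial in the $c_i$ with a repeated factor. This preserves the degree and increases the sum of the squares of the indices, so the process stops.
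Thus the products $\prod_{i\in I}c_i=2^{|I|}e_I$, $I\subset[1,n]$, form a basis of $C_n$. This proves (a) and shows that $\Lambda_n$ has dimension $2^n$.
By \eqref{cy} it is generated by $y_1,\ldots,y_n$, whose squares vanish. This proves (b).
For $i>n$ we have $c_i=0$, so \eqref{cy} first gives $y_i\in\mm^2$, and then gives (c).
\end{proof}

\begin{ex}
For $k=2$ we get $R_{2,n}=C_n$. For $k=3$ the only odd element of $J$ is $1$, so $R_{3,n}$ is generated by $e_1$ and the Chern classes.
This is the ring from which the torsion index is computed in \cite{To}.
For $k=4$ we adjoin $p_1,p_3,p_5,p_9,p_{17},\ldots$ to the Chern classes.
\end{ex}

\section{Rational cycles for forms in $I^k$.}

In this section we compute the rational cycles of bounded codimension for a long sum of generic Pfister forms.
From this we deduce the corresponding result for forms of a fixed dimension.

\begin{ntt}\label{generic}
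Given a field $F$ and $M\ge1$, consider the form
$$
\varphi_M=\mathop{\perp}_{\nu=1}^M\ \langle t_{\nu0}\rangle\otimes\langle1,t_{\nu1}\rangle\otimes\ldots\otimes\langle1,t_{\nu k}\rangle
$$
over the field $F(t)$ of rational functions in the $(k+1)M$ variables $t_{\nu a}$. Its dimension is $2n_M+2$, where $n_M=2^{k-1}M-1$.

Let $E_M=\{\pm1\}^{(k+1)M}$, with coordinate characters $x_{\nu a}$ written additively. Let $V_M$ be the direct sum of the characters
$$
x_{\nu0}+\varepsilon_1x_{\nu1}+\ldots+\varepsilon_kx_{\nu k},\qquad 1\le\nu\le M,\quad\varepsilon\in\ff_2^k,
$$
equipped with the sum of squares. The group $E_M$ acts with determinant $1$, so it acts on $X_M=X(V_M)$.
The form $\varphi_M$ is the twist of $V_M$ by the $E_M$-torsor $F(\sqrt t\,)/F(t)$. Let
$$
T_M\subset A_{n_M}=H^*(X_M(\CC),\zl)
$$
be the image of the equivariant singular cohomology $H^*_{E_M}(X_M(\CC),\zl)$.
\end{ntt}

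\begin{lem}\label{compare}
For every field $F$ we have $R(\varphi_M)\subset T_M$.
\end{lem}

\begin{proof}
We may assume that $F$ is algebraically closed. By homotopy invariance and localization for equivariant Chow groups \cite{EG}, the map
$$
\CH_{E_M}(X_M)\to\CH_{E_M}\big(X_M\times\Spec F(\sqrt t\,)\big)=\CH(X(\varphi_M))
$$
is surjective. So $R(\varphi_M)$ is the image of the forgetful map $\CH_{E_M}(X_M)\to A_{n_M}$.
By the cycle map it lies in the image of the equivariant $2$-adic \'etale cohomology in $A_{n_M}\otimes\zz_2$.

The variety $X_M$ and the action extend to a smooth proper scheme over $\zz[1/2,\sqrt{-1}]$.
Apply smooth and proper base change and the comparison theorem to the terms of the Hochschild--Serre spectral sequence. This identifies the last image with $T_M\otimes\zz_2$,
whose intersection with $A_{n_M}$ is $T_M$.
\end{proof}

\begin{ntt}
The ring $H=H^*(BE_M,\ff_2)$ is the polynomial ring in the $x_{\nu a}$. Let $\pi_i\in H$ be the sum of the $(2i+1)$-th powers of the characters of $V_M$. Thus
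$$
\pi_i=\sum_{\nu=1}^Mf_i(x_{\nu0},\ldots,x_{\nu k}),\qquad
f_i=\sum_{\varepsilon\in\ff_2^k}(x_0+\varepsilon_1x_1+\ldots+\varepsilon_kx_k)^{2i+1}.
$$
\end{ntt}

\begin{lem}\label{regular}
If $i\notin S$, then $\pi_i=0$. If $M\ge(d+1)^2$, then the elements $\pi_i$, $i\in S\cap[1,d]$, form a regular sequence in $H$.
\end{lem}

\begin{proof}
Write $2i+1=\sum_{b\in B}2^b$, so that $|B|=\alpha(i)+1$. Then
$$
f_i=\sum_\varepsilon\prod_{b\in B}\big(x_0^{2^b}+\varepsilon_1x_1^{2^b}+\ldots+\varepsilon_kx_k^{2^b}\big)=\sum_g\prod_{b\in B}x_{g(b)}^{2^b},
$$
where $g$ runs over the maps $B\to\{0,\ldots,k\}$ whose image contains $\{1,\ldots,k\}$. Different maps give different monomials.
So $f_i\neq0$ if and only if $|B|\ge k$, that is, $i\in S$.

Put $S_d=S\cap[1,d]$. For each $i\in S_d$ choose a vector $\xi_i\in\bar\ff_2^{\,k+1}$ with $f_i(\xi_i)\ne0$, and reserve $2i+1$ values of the index $\nu$.
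These reserved sets can be taken disjoint, as $M\ge(d+1)^2$. Let the corresponding vectors $(x_{\nu0},\ldots,x_{\nu k})$ be $z_i\zeta\xi_i$,
where $z_i$ is a parameter and $\zeta$ runs over the $(2i+1)$-th roots of unity. Set all other variables equal to zero.
This defines a linear subspace of dimension $|S_d|$, on which
$$
\pi_h=\sum_{i\in S_d,\ (2i+1)\mid(2h+1)}f_h(\xi_i)\,z_i^{2h+1},\qquad h\in S_d.
$$
This system is triangular, so its only zero is $z=0$. Hence the cone defined by the $\pi_h$, $h\in S_d$, has codimension $|S_d|$.
Homogeneous polynomials with this property form a regular sequence in any order.
\end{proof}

\begin{lem}\label{even}
Let $M\ge(d+1)^2$, and let $j\in S$ be odd with $j\le d$. Then $p_j$ has an even coefficient in every element of $T_M$ of degree $j$.
\end{lem}

Here we identify $A_{n_M}$ with $A$ in degrees $\le d$, by Lemma~\ref{map}.

\begin{proof}
We use a regular sequence of transgressions, in the manner of Quillen \cite{Qu}.

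Let $\ell=n_M+1$. Then $X_M(\CC)=SO(2\ell)/U(\ell)$, and its Borel construction is the pull-back of the fibration $BU(\ell)\to BSO(2\ell)$ to $BE_M$.
The odd Stiefel--Whitney classes vanish on $BU(\ell)$. So there are classes $u_i\in H^{2i}(X_M(\CC),\ff_2)$, $1\le i<\ell$, which transgress to $w_{2i+1}$.
They pull back to the suspensions of the $w_{2i+1}$ in $H^*(SO(2\ell),\ff_2)$, which are part of a simple system of generators \cite{Bo}.
Hence the $2^{\ell-1}$ products $u_I$, $I\subset[1,\ell-1]$, are linearly independent, and so they form a basis of $H^*(X_M(\CC),\ff_2)$.

By Newton's identities and induction on $i$,
$$
w_{2i+1}(V_M)\equiv\pi_i\mod(\pi_1,\ldots,\pi_{i-1}).
$$
Consider the Serre spectral sequence of the Borel construction. Its second page is $H\otimes H^*(X_M(\CC),\ff_2)$, since $E_M$ acts through a connected group. Only odd differentials can be non-zero.
We claim that for $1\le i\le d+1$ its page $2i+1$ is
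$$
H/(\pi_1,\ldots,\pi_{i-1})\otimes\big\langle u_I\mid I\cap S\cap[1,i-1]=\emptyset\big\rangle .
$$
Assume this for some $i\le d$. All factors of such a $u_I$ are present on this page, and all except $u_i$ are cycles.
By the Leibniz rule the differential sends $h\otimes u_I$ to $h\pi_i\otimes u_{I\setminus\{i\}}$ if $i\in I$, and to $0$ otherwise.
By Lemma~\ref{regular}, $\pi_i$ is zero if $i\notin S$, and is a non-zero-divisor modulo the previous $\pi$'s if $i\in S$. The claim for $i+1$ follows.

Thus the reduction modulo $2$ of an element of $T_M$ of degree $j$ is a sum of products $u_I$ with $I\cap S=\emptyset$. As $j\in S$, each of these products has at least two factors.
So this reduction is a decomposable element of $A/2$.
\end{proof}

The next step turns this information modulo $2$ into an integral statement, by using many copies of $V_M$.

\begin{prop}\label{upper}
Let $M_0=(d+1)^2$ and $M=rM_0$ with $r\ge d+1$. Then $T_M\subset R_k$ in degrees $\le d$.
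\end{prop}

\begin{proof}
We have $E_M=(E_{M_0})^r$ and $V_M=(V_{M_0})^{\oplus r}$. Taking direct sums of isotropic subspaces gives an equivariant map $(X_{M_0})^r\to X_M$ for one of the two choices of $X_M$.
The choice does not affect $T_M$, because a diagonal reflection exchanges the components equivariantly.

The classes $N_j$ are additive. So the pull-back $\Delta$ under this map satisfies
$$
\Delta(p_j)=p_j\otimes1\otimes\ldots\otimes1+\ldots+1\otimes\ldots\otimes1\otimes p_j.
$$
By the K\"unneth theorem the equivariant cohomology of $(X_{M_0})^r$ is spanned by external products and torsion classes. The latter restrict to zero in the torsion-free ring $A_{n_{M_0}}^{\otimes r}$. Hence
$\Delta(T_M)\subset T_{M_0}^{\otimes r}$.

Let $g\in T_M$ be homogeneous of degree $\le d$, and let $g_m$ be the coefficient of $p^m$ in $g$. Put $\mu=\sum_{j\in S}m_j$, so that $\mu<r$.
Apply to the $r$ tensor factors of $\Delta(g)$ the following linear forms:
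\begin{itemize}
\item for each $j\in S$, the coefficient of $p_j$, on $m_j$ of the factors;
\item the coefficient of $\prod_{j\in J}p_j^{m_j}$, on one further factor;
\item the constant term, on all remaining factors.
\end{itemize}
Only the monomial $p^m$ contributes, and the result is $g_m\prod_{j\in S}m_j!$.
By Lemma~\ref{even} the first $\mu$ linear forms take even values on $T_{M_0}$. So the result is divisible by $2^\mu$, and
$$
v(g_m)\ge\sum_{j\in S}\big(m_j-v(m_j!)\big)=w(m).
$$
By \eqref{basis} this means that $g\in R_k$.
\end{proof}

\begin{prop}\label{stable}
For $d$ and $M$ as in \ref{upper} and for every field $F$, we have $R(\varphi_M)=R_k$ in degrees $\le d$.
\end{prop}

\begin{proof}
The inclusion $\subset$ follows from \ref{compare} and \ref{upper}. The ring $R(\varphi_M)$ contains $C_{n_M}$ by Lemma~\ref{chern}(a).
It remains to show that it contains $p_j$ for $j\in J$, $j\le d$. We argue by induction on $j$.

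Let $l=\alpha(j)\le k-2$. The form $\varphi_M$ becomes hyperbolic over a tower of function fields of $M$ Pfister quadrics, each of dimension $2^k-2>2(2^l-1)$.
By \ref{vishik}(a) the class $e_{2^l-1}$ is rational modulo $2$.
We can pass from $2^l-1$ to $j$ by moving binary ones upwards, one place at a time, beginning with the highest.
Each move replaces some $i$ by $i+2^a$, where $\binom{i}{2^a}$ is odd. So $e_j$ is rational modulo $2$ by \ref{vishik}(b).

Thus $R(\varphi_M)$ contains an element $g$ of degree $j$ with $g\equiv p_j\bmod 2A$. We already know that $g\in R_k$.
So $g$ is a unit multiple of $p_j$ plus a polynomial, with coefficients in $C$, in the $p_{j'}$ with $j'\in J$ and $j'<j$.
By induction this polynomial is rational. Hence so is $p_j$.
\end{proof}

\begin{thm}\label{main}
Let $k\ge2$ and $n\ge1$, and let $F$ be a field of characteristic not $2$.
\begin{itemize}
\item[(a)] Every form $q\in I^kF$ of dimension $2n+2$ satisfies $R(q)\supset R_{k,n}$.
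\item[(b)] There are a finitely generated extension $K/F$ and a form $q\in I^kK$ of dimension $2n+2$ with $R(q)=R_{k,n}$.
\end{itemize}
\end{thm}

\begin{proof}
Take $d=N=n(n+1)/2$ in Proposition~\ref{stable}. Since $A_n$ vanishes in degrees $>N$, there are arbitrarily large $M$ for which the image of $R(\varphi_M)$ in $A_n$ is $R_{k,n}$.
Now (b) follows from Lemma~\ref{reduce}.

A form $q\in I^kF$ is Witt equivalent to a sum of scalar multiples of $k$-fold Pfister forms, and we may add hyperbolic summands to this sum.
So for $M$ large, $q\perp(n_M-n)\HH$ is obtained from $\varphi_M$ by giving the variables values in $F^\times$. Part (a) follows from Lemma~\ref{special} and \ref{rational}.
\end{proof}

\section{Degrees of splitting fields.}

It remains to read off $\tau_k(n)$ from the ring $R_{k,n}$. For $k=3$, estimates of this kind by binary digits go back to \cite{To}.

\begin{ntt}\label{tau}
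For $x\in A_n$ of degree $N$ let $\deg x\in\zl$ be its degree as a zero-cycle. By Theorem~\ref{main} and \ref{rational},
$$
\tau_k(n)=\min\{v(\deg x)\mid x\in R_{k,n}\text{ of degree }N\}.
$$
The value $\tau_k(n)$ is attained over an extension of any given field of characteristic not $2$.
\end{ntt}

\begin{thm}\label{exact}
Let $\chi$ be the irreducible character of the symmetric group on $N$ letters attached to the partition $\rho=(n,n-1,\ldots,1)$. Then
$$
\tau_k(n)=n+\min_m\Big(v(\chi(m))-\sum_jm_j+\sum_{j\in S}\alpha(m_j)\Big),
$$
where $m=(1^{m_1}3^{m_3}\ldots)$ runs over the cycle types with odd parts only, and $v(0)=\infty$.
\end{thm}

\begin{proof}
By \ref{tau} and \eqref{basis} it suffices to show that $\deg p^m=2^{n-\sum m_j}\chi(m)$.

View the $p_j$ as power sum symmetric functions. Then $A\otimes\qq$ has the basis of Schur $P$-functions $P_\mu$, indexed by the strict partitions,
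and the one-row function $Q_i$ maps to $c_i$. By \cite[\S6]{Pr} the map to $A_n\otimes\qq$ kills $P_\mu$ if $\mu_1>n$, and sends $P_\rho$ to the class of a point.
So $\deg p^m$ is the coefficient of $P_\rho$ in $p^m$.

By \cite[III.8]{Ma} there is a scalar product for which the $P_\mu$ and the $Q_\mu=2^{\ell(\mu)}P_\mu$ are dual bases, where $\ell(\mu)$ is the number of parts.
For this product the $p^m$ are orthogonal, and $\langle p^m,p^m\rangle=2^{-\sum m_j}z_m$ with $z_m=\prod_jj^{m_j}m_j!$.
Moreover, $P_\rho$ is the Schur function $s_\rho=\sum_m\chi(m)p^m/z_m$ (see \cite[III.8, Ex.~3]{Ma}). Therefore
$$
\deg p^m=\langle p^m,2^ns_\rho\rangle=2^{n-\sum m_j}\chi(m).\qedhere
$$
\end{proof}

The estimates below do not use this formula.

\begin{lem}\label{crit}
If $I\subset J$ is a finite set and $y_I\neq0$ in $\Lambda_n$, then $\tau_k(n)\le n-|I|$.
\end{lem}

\begin{proof}
A non-zero homogeneous element of the exterior algebra $\Lambda_n$ divides its top element.
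So by Lemma~\ref{chern} there is $c\in C_n$ such that $cy_I$ has degree $N$ and $v(\deg cy_I)=n$. Since $I\subset J$, the element $2^{-|I|}cy_I$ lies in $R_{k,n}$.
\end{proof}

\begin{prop}\label{bounds}
Let $s=|S\cap[1,n]|$, and let $D$ be the number of odd elements of $J\cap[1,2n]$. Then
$$
s/2\le\tau_k(n)\le s,\qquad\text{and}\qquad\tau_k(n)\ge s-D\log_2(1+s/D)\quad\text{if }k\ge3.
$$
\end{prop}

\begin{proof}
Write $\tau=\tau_k(n)$. Lemma~\ref{crit} with $I=J\cap[1,n]$ gives $\tau\le s$.

The minimum in \ref{tau} is attained at an element $x=c\prod_jp_j^{m_j}$, where $c\in C_n$ and, by Lemma~\ref{map}, $j$ runs over the $D$ odd elements of $J\cap[1,2n]$.
Let $a_j\ge0$ be minimal with $2^{a_j}j>n$, and put $u_j=\lfloor m_j/2^{a_j}\rfloor$. Then
$$
\sum_ja_j=|J\cap[1,n]|=n-s,\qquad\alpha(m_j)\le a_j+\alpha(u_j).
$$
The element $2^{\sum\alpha(m_j)}x$ lies in $C_n$. So Lemma~\ref{chern}(a) gives
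\begin{equation}\label{first}
\tau\ge n-\sum_j\alpha(m_j)\ge s-\sum_j\alpha(u_j).
\end{equation}
On the other hand, $p_j^{2^{a_j}}\equiv e_{2^{a_j}j}=0$ modulo $2A_n$. Hence
\begin{equation}\label{second}
\tau\ge\sum_ju_j.
\end{equation}
Now $\alpha(u)\le\log_2(1+u)\le u$ for every integer $u\ge0$. Adding \eqref{first} and \eqref{second} we get $2\tau\ge s$.
By concavity of the logarithm and \eqref{second},
$$
\sum_j\alpha(u_j)\le D\log_2(1+\tau/D)\le D\log_2(1+s/D).
$$
Together with \eqref{first} this gives the last inequality.
\end{proof}

For fixed $k$ the last bound is nearly attained. To see this we need long non-zero products in $\Lambda_n$.

\begin{lem}\label{powers}
Let $\sigma>n$, and write $y_\sigma=\mu_1+\ldots+\mu_r$ in $\Lambda_n$ as a sum of distinct monomials in $y_1,\ldots,y_n$. Let $\epsilon_h$ be the $h$-th elementary symmetric polynomial in
$\mu_1,\ldots,\mu_r$. Then for every $b\ge0$
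$$
\prod_{0\le a<b}y_{2^a\sigma}=\epsilon_{2^b-1}\quad\text{in }\Lambda_n.
$$
\end{lem}

\begin{proof}
For $x\in C_n$ of positive degree put $\gamma(x)=x^2/2$. We have
$$
\gamma(y_i)=y_{2i},\qquad\gamma(x+x')=\gamma(x)+xx'+\gamma(x'),\qquad\gamma(xx')=2\gamma(x)\gamma(x').
$$
So $\gamma$ takes values in $C_n$. As $\gamma(2x)=4\gamma(x)$, it induces an operation on $\mm$, and this operation kills any product of two elements of $\mm$.
Each $\mu_i$ is such a product, by Lemma~\ref{chern}(c). Since also $\mu_i^2=0$, we obtain
$$
\gamma(\epsilon_h)=\tfrac12\tbinom{2h}{h}\epsilon_{2h},\qquad\epsilon_h\epsilon_{h'}=\tbinom{h+h'}{h}\epsilon_{h+h'}.
$$
The first coefficient is odd if $h$ is a power of $2$, so $y_{2^a\sigma}=\epsilon_{2^a}$.
The second is odd if the binary expansions of $h$ and $h'$ have no one in a common place. The lemma follows.
\end{proof}

\begin{prop}\label{long}
Let $k\ge3$, $L\ge2$ and $n\ge2^L-1$. Put
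$$
\Sigma=\{\sigma\in J\mid 2^L\le\sigma<2^L+2^{L-2}\},\qquad b=\lfloor L-2-\log_2|\Sigma|\rfloor.
$$
Then $\tau_k(n)\le n-|J\cap[1,2^{L-2}]|-b\,|\Sigma|$.
\end{prop}

\begin{proof}
Note that $1\le|\Sigma|\le2^{L-2}$, so $b\ge0$. The sets
$$
I_0=J\cap[1,2^{L-2}],\qquad I_1=\{2^a\sigma\mid\sigma\in\Sigma,\ 0\le a<b\}
$$
are disjoint subsets of $J$, and $|I_1|=b\,|\Sigma|$. By Lemma~\ref{crit} it suffices to show that $y_{I_0}y_{I_1}\ne0$ in $\Lambda_n$.
As $\Lambda_n$ maps to $\Lambda_{2^L-1}$, we may assume that $n=2^L-1$.

Let $\sigma_1\le\ldots\le\sigma_r$ list the elements of $\Sigma$, each repeated $2^b-1$ times. Then $r<2^{L-2}$. Put $a_i=2^{L-1}-i$ and $a_i'=\sigma_i-a_i$. We have
$$
2^{L-2}<a_r<\ldots<a_1<2^{L-1}<a_1'<\ldots<a_r'\le n.
$$
Let $W$ be the set of these $2r$ numbers. By Lemmas~\ref{powers} and \ref{chern}(c), the element $y_{I_1}$ is a sum of products of $r$ monomials, each of length at least $2$.
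Only those of length $2$ can contribute to the coefficient of $y_W$. So this coefficient is the number, modulo $2$, of partitions of $W$ into $r$ pairs whose sums form the multiset $\{\sigma_1,\ldots,\sigma_r\}$.

The nested pairs $\{a_i,a_i'\}$ form such a partition. We claim that there is no other.
The multiset of sums determines the quantity $\sum(a+a')^2$, and hence $\sum aa'$, where both sums are over the pairs $\{a,a'\}$.
Among all partitions of $W$ into pairs, the nested one is the only one that minimizes $\sum aa'$. Indeed, suppose that the smallest element $x$ and the largest element $z$ lie in different pairs
$\{x,x'\}$ and $\{z,z'\}$. Replacing these by $\{x,z\}$ and $\{x',z'\}$ lowers the sum by $(z-x')(z'-x)>0$, and we conclude by induction on $r$. This proves the claim.

So $y_W$ occurs in $y_{I_1}$. Since $W\cap I_0=\emptyset$, the monomial $y_{I_0\cup W}$ occurs in $y_{I_0}y_{I_1}$.
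\end{proof}

\begin{thm}\label{asym}
Fix $k\ge3$ and put $\lambda=\log_2n$. As $n\to\infty$,
$$
\tau_k(n)=n-\frac{k-1}{(k-2)!}\,\lambda^{k-2}+\frac{k-3}{(k-3)!}\,\lambda^{k-3}\log_2\lambda+O(\lambda^{k-3}).
$$
\end{thm}

\begin{proof}
Take $L=\lfloor\log_2(n+1)\rfloor$. Propositions~\ref{bounds} and \ref{long} give
$$
|J\cap[1,2^{L-2}]|+b\,|\Sigma|\ \le\ n-\tau_k(n)\ \le\ |J\cap[1,n]|+D\log_2(1+s/D).
$$
Counting binary expansions, we see that the first summand on each side is $\lambda^{k-2}/(k-2)!+O(\lambda^{k-3})$.
Likewise, both $|\Sigma|$ and $D$ equal $\lambda^{k-3}/(k-3)!+O(\lambda^{k-4})$; for $k=3$ both are $1$.
Hence both $b$ and $\log_2(1+s/D)$ equal $\lambda-(k-3)\log_2\lambda+O(1)$. It remains to note that
$\frac1{(k-2)!}+\frac1{(k-3)!}=\frac{k-1}{(k-2)!}$.
\end{proof}

\begin{ex}[Dimensions below $2^{k+1}$]\label{small}
By Karpenko's theorem \cite{Ka04}, a non-zero anisotropic form in $I^k$ of dimension less than $2^{k+1}$ has dimension $2^{k+1}-2^i$ with $1\le i\le k$.
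In this dimension $n=2^k-1-2^{i-1}$ and
$$
S\cap[1,n]=\{2^k-1-2^a\mid i-1\le a\le k-1\}.
$$
Let $q$ be the form given by Theorem~\ref{main}(b). Proposition~\ref{bounds} shows that
$$
\tau(q)\ge(k-i+1)/2.
$$
The form $q$ is anisotropic. Indeed, the image of $R(q)$ in $A_n/2$ is spanned by the $e_I$ with $I\subset J$, so it does not contain $e_n$.
For an isotropic form, $e_n$ is rational, being the class of the subspaces containing a given isotropic line.

If $i\le k-2$, then $\tau(q)\ge2$. So $q$ is not divisible by a binary form, even after an extension of odd degree.
This applies to dimension $28$ in $I^4$, whereas every form of dimension $12$ in $I^3$ is divisible by a binary form \cite{Pf}.
Also, a sum of $M$ scalar multiples of $k$-fold Pfister forms has $\tau\le M$. So for $i=1$ we obtain a form of dimension $2^{k+1}-2$ whose Witt class needs at least $k/2$ such summands.
\end{ex}

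\begin{ex}[The case $k=4$]\label{I4}
We claim that in dimensions $24$, $28$ and $30$
$$
\tau_4(11)=1,\qquad\tau_4(13)=2,\qquad\tau_4(14)=3.
$$
Here $S\cap[1,14]=\{7,11,13,14\}$, so $s=2,3,4$ respectively. We have $7+11=18\in J$. So Lemma~\ref{chern}(c) allows us to apply Lemma~\ref{crit} to $I=(J\cap[1,n])\cup\{18\}$.
This gives $\tau_4(n)\le s-1$, and the first two values follow from Proposition~\ref{bounds}.

Suppose that $\tau_4(14)=2$. Then \eqref{first} and \eqref{second} are equalities, two of the $u_j$ equal $1$, and the others vanish.
Consequently $y_{J\cap[1,14]}\,y_\sigma y_{\sigma'}\neq0$ in $\Lambda_{14}$ for some $\sigma,\sigma'\in J$ larger than $14$.
So $y_\sigma y_{\sigma'}$ has non-zero image in the quotient of $\Lambda_{14}$ which is the exterior algebra on $y_7,y_{11},y_{13},y_{14}$.
By Lemma~\ref{chern}(c), the pair $\{\sigma,\sigma'\}$ is then one of $\{18,27\}$, $\{20,25\}$, $\{21,24\}$. None of these lies in $J$, which proves the claim.

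Rost \cite{Ro} showed that every form of dimension $14$ in $I^3$ is Witt equivalent to the transfer of a scalar multiple of a Pfister form from a quadratic \'etale algebra $F'$.
Any such transfer has $\tau\le2$. Indeed, the Pfister form is split by some $F'(\sqrt a)$, and the Weil restriction of $\Spec F'(\sqrt a)$ has degree $4$ over $F$.
Hence the analogous statement for dimension $30$ in $I^4$ is false.
\end{ex}

\begin{rem}
As with the torsion index, our upper bounds concern the greatest common divisor of the degrees.
They say that every form in $I^k$ of dimension $2n+2$ is split by an extension of degree $2^eu$ with $e\le\tau_k(n)$ and $u$ odd, and they give no control over $u$.
The lower bounds apply to each splitting field: for the form of Theorem~\ref{main}(b), every finite splitting field has degree divisible by $2^{\tau_k(n)}$.
\end{rem}

\end{document}
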